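# On the Optimal Qubit Cost of Automated Encoding in the Quantum IO Monad

Claude

*Autonomous unpublished manuscript*

**Abstract.** Quantum programs will have to be encoded against noise, and the encoding ought to be added automatically. Barratt gave such a conversion for the Quantum IO Monad (QIO), protecting each qubit between operations with a code of three or seven qubits. The conversion presented here tolerates faults of small probability $p$ in every operation. For large programs it uses $1+O(p\log^2(1/p))$ physical qubits per program qubit, all ancillas included. The best explicit bound we know of was $1+O(p^{1/A})$, for a very large constant $A$. We also prove that every scheme built from two-qubit gates needs $1+(1-o(1))\,p\log^2(1/p)$. This determines the optimal redundancy up to a constant factor, and shows that it exceeds the quantum capacity bound by a factor of order $\log(1/p)$.

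## 1 Introduction

Every qubit spent on error correction is a qubit that the programmer cannot use. A tool that adds error correction automatically should therefore be judged both by the noise it tolerates and by its *redundancy*, the number of extra physical qubits per program qubit.

Barratt [5] showed how to traverse a QIO program and replace each construct by an encoded version. His default gates decode their arguments before acting, so one fault can corrupt the result. Fully fault-tolerant schemes can have arbitrarily small redundancy if the noise is weak enough, as shown by Gottesman [13] and by Fawzi, Grospellier and Leverrier [10]. Gay and Granha Jeronimo [12] recently achieved redundancy $r$ against a fraction $\Omega(r^A)$ of adversarial faults per step, with an exponent $A$ that they describe as very large. For independent faults of probability $p$ this gives redundancy $O(p^{1/A})$.

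In the other direction, Fawzi, Müller-Hermes and Shayeghi [11] bounded the overhead below by the inverse quantum capacity of the noise (see also [18]). For weak depolarising noise this gives a redundancy of order $p\log(1/p)$. They asked for the true limit as a function of the noise.

We show that for two-qubit gates and weak depolarising noise the limit is $\Theta(p\log^2(1/p))$, and that an automatic conversion of QIO programs attains it. The main ingredient is a code whose two halves use each other as workspace while both remain encoded.

## 2 The Quantum IO Monad

QIO is a Haskell interface to quantum computation, due to Altenkirch and Green [3]. Its programs are built from four constructors.

```haskell
data QIO a = QReturn a
           | MkQbit Bool (Qbit -> QIO a)
           | ApplyU U (QIO a)
           | Meas Qbit (Bool -> QIO a)
```

We assume that each unitary has been flattened into the gates $\mathsf H,\mathsf S,\mathsf T$ and CNOT. The decompositions of [4], followed by Solovay–Kitaev approximation, do this to any accuracy without extra qubits. An *instruction* is an allocation, a gate or a measurement. We write $n$ and $T$ for bounds on the numbers of qubits and instructions along every execution path. Ancillas declared by `ulet` count towards $n$.

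A physical program runs on $N$ qubits. In each step the qubits are partitioned into *locations*, each being a one- or two-qubit unitary, a wait, a one-qubit measurement or a reset. Any two qubits may interact. As in [11, 12, 13], the classical host is noiseless, takes no time, and may use all earlier outcomes.

Under *noise of strength $p$*, each location is faulty independently with probability at most $p$. Arbitrary channels act on the qubits of a faulty location just before and after it. Under *depolarising noise of rate $p$*, each qubit independently suffers $X$, $Y$ or $Z$ after every step, with probability $p/3$ each. This is noise of strength $2p$. Logarithms are to base two unless written $\ln$.

**Theorem 1.** *There are constants $p_0>0$ and $C$ with the following property. Let $0<p\le p_0$, $0<\varepsilon\le 1/2$ and $\Gamma=p^{-1}\log(nT/\varepsilon)$. Every QIO program with bounds $n,T$ can be converted into a physical program on*
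$$N\le\bigl(1+Cp\log^2(1/p)\bigr)\,n+\Gamma^C$$
*qubits that runs for at most $T\,\Gamma^C$ steps. Under any noise of strength $p$, its result is within total variation distance $\varepsilon$ of the ideal result. Except with probability $\varepsilon$, a fixed ideal decoder would recover the program's exact quantum state after every instruction. For fixed $p$, the host's work per step is polynomial in $N$.*

A lower bound must concern the preservation of quantum states, since a free host could otherwise simulate the program. Following [11], we say that a physical program *stores $n$ qubits with error $\varepsilon$* if, placed between some noiseless encoder and decoder, it has entanglement fidelity at least $1-\varepsilon$ on half of $n$ Bell pairs. The encoder and decoder may use the host's memory.

**Theorem 2.** *Suppose a physical program stores $n$ qubits with error $\varepsilon$ for at least $\log(1/p)$ steps under depolarising noise of rate $p$. Then*
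$$N\ge\bigl(1+(1-o(1))\,p\log^2(1/p)\bigr)\bigl((1-2\varepsilon)n-1\bigr),$$
*where $o(1)$ depends only on $p$ and tends to zero with it.*

The two redundancies agree up to a constant factor when $n\to\infty$, $\varepsilon\to0$ and $\log(T/\varepsilon)=n^{o(1)}$. From now on $p$ is assumed sufficiently small.

## 3 Implementing Fault Tolerance in QIO

A rough estimate shows the difficulty. If the data interact only with $rn$ ancillas, a typical data qubit is inspected once in $1/r$ steps. Errors then reach density $p/r$, which suggests $r\gtrsim\sqrt p$. To do better, we let the data qubits compute the syndromes themselves.

### 3.1 Introducing an Encoded Block

Set
$$M=\lceil p^{-6/5}\rceil,\quad \mu=\lceil\log M\rceil,\quad L=5000\mu,\quad t=\lceil 30pML\rceil,\quad \theta=\frac1{8t},\quad s=1600\,t\mu .$$
As $p\to0$, both $t$ and $s$ are $M^{1/6+o(1)}$. Also $\theta s=200\mu$ and
$$s/M=O\bigl(p\log^2(1/p)\bigr).\tag{1}$$

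A *level-1 block* has two halves of $M$ qubits and is served by $s$ ancillas $y_1,\dots,y_s$. Each half carries its own CSS code, given by binary $s\times M$ matrices $H_X,H_Z$ with $H_XH_Z^{\top}=0$. The block encodes at least $2M-4s$ qubits. Call a matrix *light* if its rows have weight at most $2\theta M$ and its columns have weight at most $500\mu$.

**Measuring the checks.** Let $H_Z$ be light, with rows $h_1,\dots,h_s$. In the *other* half choose disjoint groups $W_1,\dots,W_s$ of $\lfloor M/s\rfloor$ qubits. We use two CNOT circuits, each derived from $H_Z$ by a fixed rule.

- *Scatter.* For each $i$, share the support of $h_i$ evenly among the qubits of $W_i$, and add each qubit of the support into its assigned qubit. These gates form a bipartite graph of degree at most $500\mu$. By König's edge-colouring theorem they fit into $500\mu$ steps.
- *Fold.* For each $i$, compute the parity of $W_i$ in place with a binary tree, add it into $y_i$, and undo the tree. This takes at most $2\mu+1$ steps.

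A *round* for $H_Z$ resets the ancillas, applies fold, scatter, fold, scatter, and measures the ancillas. It ends with an $X$-type correction on the checked half, specified below.

Suppose the checked half has basis value $x$ and $W_i$ has parity $w_i$. The two folds add $w_i$ and $w_i+h_i\cdot x$ into $y_i$, and the second scatter restores $W_i$. So the round measures $H_Zx$ and acts as the identity on the borrowed half. Borrowing qubits in an unknown state in this way goes back to Barenco et al. [4].

A round for $H_X$ reverses the CNOTs and exchanges $X$ with $Z$ in the preparations, measurements and corrections. The four rounds of a block together take fewer than $L$ steps and have at most $3ML$ locations.

**Listing the errors.** One fault can now spread to many qubits, but there are few possible faults, so we can list their effects. Flag schemes [8] also decode against such lists. We describe $X$ errors on one half, which are detected by its matrix $H_Z$. The other three cases are symmetric.

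Let $\mathcal U$ be the row space of that half's $H_X$, and put $\|v\|=\min_{u\in\mathcal U}|v+u|$. Let $\mathcal G\subseteq\mathbb F_2^M$ consist of zero, the unit vectors, and every $X$ error left on this half by a single Pauli fault in one of the *other three* rounds. Then $|\mathcal G|\le 1+M+48ML\le M^2$. Let $\mathcal E$ be the set of sums of $10t$ elements of $\mathcal G$.

In its own $H_Z$ round the half acts only as a control, so a fault there adds at most a unit vector to its $X$ error. Thus $\mathcal G$ covers all four rounds, yet is determined by the other three matrices. This is what allows us to choose $H_Z$ at random.

**Lemma 3.** *There are four light matrices such that the following hold for $H_Z$, and symmetrically for each of the others.*

*(a) If $v\in\mathcal E+\mathcal E$ has $\|v\|>8t$, and $F$ is a set of at most $2t$ positions, then more than $2t$ rows $h_i$ vanish on $F$ and have $h_i\cdot v=1$.*

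*(b) If $0<\|v\|\le 8t$ then $H_Zv\ne0$.*

*Proof.* Independently for each half, draw the entries of $H_X$ and $H_Z$ as independent bits of mean $\theta$, conditioned on $H_XH_Z^\top=0$. Put $\lambda=1-2\theta$. An unconditioned row $h$ satisfies $\mathbb E(-1)^{h\cdot v}=\lambda^{|v|}$, so for every $H_X$,
$$\Pr[H_Xh=0]=2^{-s}\sum_{z\in\mathbb F_2^s}\lambda^{|zH_X|}\ge2^{-s}.$$
The conditioning event therefore has probability at least $2^{-s^2}$.

Call a matrix *spread* if its rows have weight at most $2\theta M$ and every nonempty sum of rows has weight at least $\theta M/2$. Before conditioning, the coordinates of such a sum are independent with mean at least $\theta$. By Chernoff bounds, a conditioned matrix fails to be spread with probability at most
$$2^{s^2}\bigl(2^se^{-\theta M/8}+se^{-\theta M/3}\bigr)=o(1).$$

Fix a spread $H_X$. The rows of $H_Z$ are then independent, and each satisfies
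$$\mathbb E(-1)^{h\cdot v}=\frac{\sum_{u\in\mathcal U}\lambda^{|v+u|}}{\sum_{u\in\mathcal U}\lambda^{|u|}}.$$
A coset of $\mathcal U$ has at most one element of weight below $\theta M/4$. In each sum, the terms other than the largest therefore total at most $\eta=2^se^{-\theta^2M/2}\le e^{-\sqrt M}$. Hence
$$\Bigl|\Pr[h\cdot v=1]-\tfrac12\bigl(1-\lambda^{\|v\|}\bigr)\Bigr|\le\eta.\tag{2}$$
In particular each entry of $h$ has mean at most $\theta+\eta$. A column has expected weight at most $250\mu$, and exceeds $500\mu$ with probability at most $e^{-250\mu/3}=o(1/M)$. By symmetry, all four matrices are spread and light with probability $1-o(1)$.

Now fix spread and light values of the three matrices other than $H_Z$. This fixes $\mathcal E$, and (2) still holds.

For (a) we may take $|F|=2t$. By (2), each row vanishes on $F$ and has $h\cdot v=1$ with probability at least
$$\tfrac12(1-e^{-2})-\eta-2t(\theta+\eta)\ge\tfrac16 .$$
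So the number of such rows exceeds $s/12>2t$, except with probability $e^{-s/48}\le e^{-33t\mu}$. There are at most $M^{40t}M^{2t}\le e^{30t\mu}$ pairs $(v,F)$. Thus (a) fails with probability $o(1)$.

For (b) we may take $|v|=\|v\|=w\le 8t$. Since $2\theta w\le2$, equation (2) gives $\Pr[h\cdot v=1]\ge\theta w/3$. Thus (b) fails with probability at most $\sum_{w\ge1}M^we^{-200\mu w/3}=o(1)$.

A union bound over the four matrices completes the proof. ∎

Fix such matrices. They depend only on $p$ and can be found by exhaustive search.

**Correcting.** Say that $e$ *explains* the outcomes $\sigma$ of a round if there are a set $F$ of at most $t$ positions and a set $D$ of at most $t$ rows such that $\sigma_i=h_i\cdot e$ whenever $i\notin D$ and $h_i$ vanishes on $F$. The round applies $X^{\hat e}$ for the first $\hat e\in\mathcal E$ that explains $\sigma$. If there is none it does nothing.

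**Lemma 4.** *Suppose an $H_Z$ round starts with $X$ error $e\in\mathcal E+\mathcal U$ and has at most $t$ faulty locations, all with Pauli faults. Then $\|e+\hat e\|\le8t$. The final $X$ error is $e+\hat e$ plus at most one unit vector per faulty location.*

*Proof.* Each location touches at most one qubit of the checked half and at most one set $W_i\cup\{y_i\}$. Let $F$ and $D$ record those touched by faults. An $X$ fault at position $q$ reaches only the groups whose rows contain $q$, and an $X$ fault in $W_i\cup\{y_i\}$ stays there. Errors already present on the borrowed half do not affect the outcomes, because the ideal round works for every state of that half. So $e$ explains $\sigma$.

Adding an element of $\mathcal U$ changes no $h_i\cdot e$, so we may assume $e\in\mathcal E$. Then $\hat e$ exists, with its own sets $\hat F$ and $\hat D$. Every row that vanishes on $F\cup\hat F$ and has $h_i\cdot(e+\hat e)=1$ belongs to $D\cup\hat D$. Lemma 3(a) gives $\|e+\hat e\|\le8t$. The last claim holds because the checked half is never a CNOT target. ∎

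### 3.2 Introducing an Encoded Register

Level-1 blocks will occasionally fail. We add outer codes whose rates tend rapidly to one, an idea used by Yamasaki and Koashi [19]. Their checks will be needed so rarely that we can afford to perform them expensively.

Suppose a level-$j$ block has $n_j$ physical and $k_j$ logical qubits, where $n_1=2M$. Put $u_j=\lceil2n_j^{1/6}\rceil$. A level-$(j+1)$ block consists of $n_j$ level-$j$ blocks, its *children*. Each child holds one symbol of $\mathbb F_{2^{k_j}}$. On these symbols we use the CSS code formed from nested Reed–Solomon codes of length $n_j$ and dimensions $2u_j$ and $n_j-2u_j$, a polynomial code as in [1]. It corrects $u_j$ symbol errors in polynomial time. Thus $n_{j+1}=n_j^2$ and $k_{j+1}=k_j(n_j-4u_j)$. By (1),
$$\frac{k_j}{n_j}\ge1-\frac{2s}M-\sum_{i\ge1}\frac{4u_i}{n_i}=1-O\bigl(p\log^2(1/p)\bigr),\tag{3}$$
since the sum is $O(M^{-5/6})=O(p)$. In particular $n_j\le2^{k_j}$, so the Reed–Solomon codes exist.

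Each level has a decoder, which maps an exact syndrome to a Pauli $\hat E$ with that syndrome. At level 1 it chooses from the four lists $\mathcal E$ whenever possible. At higher levels it decodes the children and then the outer code. Call a Pauli error $E$ *harmless* if $\hat EE$ is a stabiliser up to phase. We use two facts.

- At level 1, an error whose four components lie in their sets $\mathcal E+\mathcal U$ is harmless. Indeed, by Lemma 3, an element of $\mathcal E+\mathcal E$ with zero syndrome lies in $\mathcal U$.
- At level $j+1$, an error that is harmless on all but $u_j$ children is harmless.

**Factories.** Following Gottesman [13], we operate on these blocks with resource states prepared under a conventional concatenated code. We need the following known result; see also [9].

**Lemma 5** ([2, 13]). *There is a constant $\kappa$ such that the following holds for all small $p$. For every $\delta\in(0,1/2]$ and every state made from $|0\cdots0\rangle$ by at most $m$ gates on at most $m$ qubits, there is a physical circuit, called a factory, of width and fixed duration $\mathrm{poly}(m,\log(1/\delta))$. Its faulty locations determine whether it has failed and, if not, a set of damaged outputs. Unless it has failed, it produces the desired state up to a channel on the damaged outputs. It fails with probability at most $\delta$, and any $d$ given outputs are all damaged with probability at most $(\kappa p)^d$.*

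We recall the construction. Simulate the circuit with one level of Steane's code, append a constant-size decoder to each output, and iterate. Suppose that any $d'$ locations are faulty and any $d$ outputs damaged with joint probability at most $q^{d'}z^d$. Level reduction [2] removes one level and replaces $(q,z)$ by $(O(q^2),z+O(q))$. This is because a reduced fault needs two faults of its own, and a newly damaged output needs a fault in its decoder. Starting from $(p,0)$, the value $q$ falls doubly exponentially and $z$ stays $O(p)$. Failure means that a fault survives all the reductions.

**Teleporting a block.** We combine gate teleportation [14] with Knill's error correction [16]. Let $V$ be the encoding isometry of one or two blocks, which is real. Let $K$ be the identity, a logical gate, or the projector $|0\rangle\langle0|$ on one logical qubit. A factory prepares the state proportional to
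$$\sum_xV|x\rangle\otimes VK|x\rangle .$$
We Bell-measure the data against the first half of this state, position by position. Write the outcomes as a Pauli $B$. For data $EV\psi$, the second half is left in a multiple of
$$VKV^\dagger BEV\psi .$$
This vanishes unless $B$ and $E$ have the same syndrome. The host therefore decodes the syndrome of $B$ and computes the logical Pauli $P=V^\dagger B\hat EV$. If $E$ is harmless, the output is $VKP\psi$. The host finishes as follows.

- If $K$ is Clifford, it applies the logical Pauli $KPK^\dagger$ and obtains $VK\psi$.
- If $K=\mathsf T$, it applies $P$. Up to phase $P\mathsf TP=\mathsf T^{\pm1}$, with known sign. If the sign is negative, an $\mathsf S$ instruction follows.
- If $K=|0\rangle\langle0|$, it applies $P$. Then $PKP=|b\rangle\langle b|$ for a known bit $b$, which it reports as the measurement outcome.

A logical Pauli is a product of physical ones, so teleportation takes four steps. The case $K=I$ is called a *refresh*. It replaces any Pauli error $E$ by $\hat EE$.

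At level $j$ we use factories with $\delta=e^{-n_j}$. The resource states have circuits of size $O(n_j^2)$. Hence there is an absolute integer $a$ such that each factory, together with its teleportation, uses at most $n_j^a$ qubits and $n_j^a$ steps.

### 3.3 Converting a QIO Program

Let $J\ge2$ be least with $n_J^{1/6}\ge2\ln(nT/\varepsilon)$. Then $n_J\le\Gamma^{O(1)}$. The program's qubits are kept in $\lceil n/k_J\rceil$ level-$J$ blocks.

Time is divided into *periods*. Each consists of a four-step *slot* for teleportations, followed by the four rounds on every level-1 block. For $2\le j\le J$, put $\tau_j=n_j^{2a}$. The level-$j$ blocks fall due in rotation, each once every $\tau_j$ periods, spread as evenly as possible. A due block is refreshed, unless it is already being teleported by an instruction or as part of a larger block. Measured qubits return to a common pool.

The conversion is the traversal of [5], with this schedule as its state.

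```haskell
ftQIO :: QIO a -> StateT Schedule QIO a
ftQIO (QReturn a)  = return a
ftQIO (MkQbit b f) = allocate b >>= ftQIO . f
ftQIO (ApplyU u m) = mapM_ gate (flatten u) >> ftQIO m
ftQIO (Meas q f)   = measure q >>= ftQIO . f
```

The functions `gate` and `measure` book a level-$J$ teleportation $n_J^a$ periods ahead, and run the schedule until it is done. The plan for each slot is thus fixed before any of its factories starts. Factories are timed to finish as their slot begins.

The function `allocate` returns an unused logical qubit, flipped if required. When a new block is needed, it books a factory for $V|0\cdots0\rangle$ and adopts the output during the slot.

**Counting qubits.** The blocks occupy $N_0=\lceil n/k_J\rceil n_J$ qubits, and their ancillas occupy $N_0s/(2M)$. At most $N_0/(n_j\tau_j)+1$ level-$j$ refreshes occur in a period. At any moment their factories therefore occupy at most
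$$n_j^{2a}\Bigl(\frac{N_0}{n_j\tau_j}+1\Bigr)=\frac{N_0}{n_j}+n_j^{2a}$$
qubits. The current instruction needs $n_J^a$ more. Summing over $j$ and using (1) and (3) gives the bound on $N$ in Theorem 1.

There are $O(Tn_J^a)$ periods of $O(\mu)$ steps, which gives the time bound. The host uses tables depending only on $p$, Reed–Solomon decoding and linear algebra. It remains to prove correctness.

**Counting faults.** A position of a block is *spoilt* in a slot if one of the at most twelve locations serving it is faulty, or one of its two resource qubits is damaged. We give weights to three kinds of *event*:

1. a given location of a round is faulty, with weight $p$;
2. a given position is spoilt in a given slot, with weight $(12+2\kappa)p$;
3. a given level-$j$ block receives the output of a failed level-$j$ factory in a given slot, with weight $e^{-n_j}$.

Any set of events within one level-$J$ block occurs with probability at most the product of its weights. To see this, choose a cause for each spoilt position, and condition on the factories and locations in the order in which they start. Each is chosen before its faults are drawn, so independence and Lemma 5 apply. A failed factory counts as damaging nothing. Then sum over the choices of causes.

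A level-1 block is *hit* in a period if at least $t$ of its events of the first two kinds occur in that period. A level-$(j+1)$ block is hit in period $i$ if its event of the third kind occurs then, or if more than $u_j$ of its children are hit at some time in periods $i-\tau_{j+1},\dots,i$.

**Lemma 6.** *A given level-$j$ block is hit in a given period with probability at most $\exp(-n_j^{1/6})$.*

*Proof.* Unfolding the definition gives a family of sets of events, one of which must occur in full for the block to be hit. Let $\delta_j$ bound the sum of their product weights. We show that we may take $\delta_j=\exp(-n_j^{1/6})$.

At level 1, the weights of a period's events total at most $3MLp+2M(12+2\kappa)p\le4MLp$. The sets of size $t$ have total weight at most
$$(4MLp)^t/t!\le(4e/30)^t\le e^{-t}\le\exp(-n_1^{1/6}).$$
Different children have disjoint events, so the total at level $j+1$ is at most
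$$e^{-n_{j+1}}+\bigl(n_j(\tau_{j+1}+1)\delta_j\bigr)^{u_j+1}.$$
Since $\tau_{j+1}=n_j^{4a}$ and $n_j\ge n_1$ is large, the bracket is at most $\exp(-n_j^{1/6}/2)\le1/2$. The second term is then at most $\frac12\exp(-n_j^{1/3})=\frac12\exp(-n_{j+1}^{1/6})$, and so is the first. ∎

**Following the errors.** Suppose for now that all faults, and all errors on resource states, are Paulis. An error on the first half of a resource, or in a Bell measurement, is equivalent to an error on the incoming data at the same position. A slot thus has three stages: errors are added, the teleported blocks are ideally corrected at the slot's *midpoint*, and further errors are added.

Unless a factory has failed, the added errors lie on spoilt positions. A newly created block has no error at the midpoint. A *checkpoint* is the end of a period or the instant just before a midpoint. Errors are taken modulo stabilisers.

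**Lemma 7.** *Suppose a block has no error just after the midpoint in period $i_0$. Consider a later checkpoint, in period $i_1$, such that no larger block containing it is corrected in between. Suppose that in periods $i_0,\dots,i_1$ the block is not hit and receives no qubits from a failed factory of a higher level. Then its error at the checkpoint is harmless.*

*Proof.* We use induction on the level.

At level 1 we claim that the $X$ error on a half lies in $\mathcal E+\mathcal U$ at every checkpoint and at the start of every $H_Z$ round. Before the first such round, it is a sum of at most $t$ elements of $\mathcal G$. Afterwards, apply Lemma 4 to the latest $H_Z$ round. Modulo $\mathcal U$, the error is a sum of at most $8t$ unit vectors and one element of $\mathcal G$ for each event since that round began. The corrections of the other rounds do not affect this component. These events lie in two consecutive periods, so there are at most $2t$ of them. This proves the claim. The other three components are symmetric, so the error is harmless.

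At level $j+1$, suppose first that the block is not itself corrected between the two instants. The schedule then gives $i_1-i_0\le\tau_{j+1}$. As the block is not hit in period $i_1$, at most $u_j$ children are hit in periods $i_0,\dots,i_1$. The block's own factories have not failed, so every other child satisfies the hypotheses and has a harmless error. The block's error is therefore harmless.

In general, apply this argument to the successive stretches between the block's corrections. Each stretch ends with a harmless error, which the correction removes. ∎

*Proof of Theorem 1.* By Lemma 6 and the choice of $J$, the probability that any level-$J$ block is ever hit is at most
$$n\cdot O(Tn_J^a)\exp(-n_J^{1/6})\le nT\exp(-n_J^{1/6}/2)\le\varepsilon .$$

Reveal the faulty locations one period at a time, counting each factory with the period that uses it. Suppose no level-$J$ block has been hit so far. Fix a *branch*, meaning all outcomes and a Kraus operator for every fault and every discarded system. Expand the faults in Paulis. This also covers failed factories, since every vector is a linear combination of Paulis applied to the intended resource.

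Lemma 7 applies to each nonzero term. At the end of a period the state is therefore $\widetilde V\psi$, where $\psi$ is the ideal logical state and
$$\widetilde V=\sum_{E\text{ harmless}}\alpha_EEV .$$
Harmless errors with the same syndrome agree on the code up to phase. Those with different syndromes have orthogonal images. Hence the ideal decoder recovers $\psi$, and we may normalise $\widetilde V$ to be an isometry.

The evolution of the errors does not depend on the logical state. If the next period has no level-$J$ hit, each of its branches $\beta$ therefore maps $\widetilde V\varphi$ to $c_\beta\widetilde V_\beta K_\beta\varphi$ for every $\varphi$. Here $\widetilde V_\beta$ is an isometry and $K_\beta$ is the ideal logical operation. Trace preservation gives
$$\sum_\beta|c_\beta|^2K_\beta^\dagger K_\beta=I .$$
For a measurement, $K_\beta$ is one of two complementary projectors, so the weights $|c_\beta|^2$ sum to one for each outcome. Each outcome thus has exactly its ideal probability.

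The converted and ideal programs can therefore be coupled to agree until the first level-$J$ hit. ∎

The same argument applies to encoded inputs entangled with a reference. The scheme therefore also stores $n$ qubits in the sense of Theorem 2.

## 4 The Cost of Any Encoding

Each step of noise creates about $p\log(1/p)$ bits of entropy per qubit. When redundancy is small, few qubits can be measured. Two-qubit gates then need about $\log(1/p)$ steps to bring a typical error to a measurement, and entropy accumulates meanwhile. Baspin, Fawzi and Shayeghi [6] exploited a related accumulation for geometrically local circuits. The proof below assumes no geometry and allows adaptive, non-Clifford circuits.

*Proof of Theorem 2.* Put $\Lambda=\log(1/p)$, $I_0=(1-2\varepsilon)n-1$ and $\Delta=N-I_0$. It suffices to show that $\Delta\ge(1-o(1))p\Lambda^2N$. We may therefore assume $\Delta\le p\Lambda^2N$. We study the first $\ell=\lfloor\Lambda-5\log\Lambda\rfloor$ steps.

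Let $Q$ be the physical qubits and $R$ the reference half of the Bell pairs. We may assume that the host keeps its entire record, including its random choices. We treat a reset as a recorded measurement followed by a flip. The entropies $S$ below are those of states conditioned on the record, and $\mathbb E$ averages over records.

*Consequences of storage.* Pauli twirling the decoded state preserves its fidelity, makes it Bell-diagonal, and does not increase its coherent information. A Bell-diagonal state of fidelity at least $1-\varepsilon$ has entropy at most $1+2\varepsilon n$, and so has coherent information at least $I_0$. By data processing, at every earlier time,
$$\mathbb E[S(Q)-S(RQ)]\ge N-\Delta.\tag{4}$$

Let $m_i$ qubits be measured in step $i$. Just afterwards they are pure, so $S(Q)\le N-m_i$, and (4) gives $\mathbb E\,m_i\le\Delta$. Since $S(Q)\le N$, it also gives
$$\mathbb E\,S(RQ)\le\Delta.\tag{5}$$
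By (4) and the Araki–Lieb inequality, $\mathbb E\,S(R)\ge N-\Delta$. The nonnegative quantity $N+S(Q|R)$ therefore has mean at most $2\Delta$.

By Markov's inequality, with probability at least $1-2/\Lambda$ the record after step $\ell$ satisfies
$$\sum_{i\le\ell}m_i\le p\Lambda^4N,\qquad N+S(Q|R)\le2p\Lambda^3N.\tag{6}$$
Fix such a record. This fixes every gate and measurement projector in the $\ell$ steps.

*Postponing the unobserved noise.* Put $\mathcal C_{\ell+1}=\emptyset$. Let $\mathcal C_i$ consist of $\mathcal C_{i+1}$, its partners in the gates of step $i$, and the qubits measured in step $i$. Then $|\mathcal C_i|\le2|\mathcal C_{i+1}|+m_i$, so
$$|\mathcal C_i|\le2^\ell p\Lambda^4N\le N/\Lambda .$$

Call the gates of step $i$ outside $\mathcal C_i$, and the noise after step $i$ outside $\mathcal C_{i+1}$, *late*. A late operation shares no qubit with any subsequent operation that is not late. All late operations can thus be moved to the end, keeping their order.

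They are trace preserving, so the normalised conditional state arises from some state of $RQ$ by $\ell$ stages. Each stage is a unitary on $Q$ followed by independent depolarising noise on at least $(1-1/\Lambda)N$ qubits. These stages fix $S(R)$ and, being unital, never decrease $S(RQ)$. The second inequality of (6) therefore holds after each of them.

*The entropy gained in a stage.* Let $P_q$ be the random Pauli applied to a noisy qubit $q$ in this stage. The increase in $S(RQ)$ equals the mutual information between the family $(P_q)_q$ and the output $RQ$. As the $P_q$ are independent, this is at least $\sum_qI(P_q:RQ)$.

In the output state, put $\gamma_q=1+S(q\,|\,R,Q\setminus q)\ge0$. The chain rule and strong subadditivity give
$$\sum_{q\in Q}\gamma_q\le N+S(Q|R)\le2p\Lambda^3N .$$
So at least $(1-2/\Lambda)N$ of the noisy qubits have $\gamma_q\le\gamma:=2p\Lambda^4$.

Take such a qubit. We apply the decoupling argument of Schumacher and Westmoreland [17]. If $O$ purifies the output state $\rho$, then $\gamma_q$ is the relative entropy $D(\rho_{qO}\,\|\,\tfrac I2\otimes\rho_O)$. The squared fidelity of these two states is therefore at least $2^{-\gamma}\ge1-\gamma$. By Uhlmann's theorem, an isometry on $R$ and $Q\setminus q$ extracts a qubit $q'$ such that the pair $qq'$ fails the test for a fixed Bell state with probability $\beta\le\gamma$.

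Given $P_q=I$, the pair passes with probability at least $1-\gamma/(1-p)\ge1-2\gamma$. Any other value of $P_q$ commutes with the isometry and maps that Bell state to an orthogonal one. So, given $P_q\ne I$, the pair fails with probability $\alpha\ge1-2\gamma$. Data processing gives
$$I(P_q:RQ)\ge p\,D\bigl(\mathrm{Ber}(\alpha)\,\|\,\mathrm{Ber}(\beta)\bigr)\ge p\bigl((1-2\gamma)\log(1/\gamma)-1\bigr)=(1-o(1))\,p\Lambda .$$

*Summing.* Each stage adds at least $(1-o(1))p\Lambda N$ to $S(RQ)$, and there are $\ell=(1-o(1))\Lambda$ stages. Every record satisfying (6) thus has $S(RQ)\ge(1-o(1))p\Lambda^2N$. These records have probability $1-o(1)$, so (5) gives $\Delta\ge(1-o(1))p\Lambda^2N$. ∎

## 5 Conclusions

An arbitrary QIO program can be converted automatically into one that tolerates faults in all of its operations. For large programs the redundancy is $O(p\log^2(1/p))$, and no scheme using two-qubit gates does better by more than a constant factor against depolarising noise. One logarithm is the information needed to locate a fault. The other is the time needed to bring that information to a measurement.

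The result is asymptotic. The constant $C$ is very large, $p_0$ is very small, and the level-1 matrices and decoders come from a search that depends on $p$. The Haskell fragment is a specification, and no implementation is reported.

Other schemes remain stronger on other measures. Gay and Granha Jeronimo [12] tolerate adversarial faults for unlimited time, whereas we assume independent faults and pay an additive polylogarithmic number of qubits. Han and Liu [15] achieve logarithmic time overhead, whereas ours is polylogarithmic per instruction. We do not know whether either property can be combined with optimal redundancy, or whether the leading constant in Theorem 2 can be attained.
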